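\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\AG}{A_\Gamma}
\newcommand{\UG}{U(A_\Gamma)}
\newcommand{\inv}{^{-1}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{definition}[prop]{Definition}

\title{Dehn functions of automorphism groups of RAAGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
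We prove that for every right-angled Artin group $\AG$ the groups $Aut(\AG)$ and $Out(\AG)$, and the untwisted subgroup $\UG$, satisfy an exponential isoperimetric inequality. We give a condition on $\Gamma$ under which the Dehn function is exactly exponential. The same methods show that the pure symmetric automorphism group of $F_n$ has exponential Dehn function for $n\geq 4$, so is neither automatic nor CAT(0), and that $Out(F_n)$ has superpolynomial filling functions for cycles of every dimension from $1$ to $(n-1)/2$.
\end{abstract}

\maketitle

\section{Introduction}

A right-angled Artin group, or RAAG, is a group $\AG$ with one generator for each vertex of a finite simplicial graph $\Gamma$ and one commutation relation for each edge. As $\Gamma$ runs from the discrete graph to the complete graph, $Out(\AG)$ runs from $Out(F_n)$ to $GL(n,\Z)$, and a basic problem is to decide which features of these two groups survive in between. This paper is about the {\em Dehn function}, whose value at $\ell$ is the number of relators needed to reduce any null-homotopic word of length at most $\ell$ to the empty word. As usual it is considered up to linear rescaling, which makes it independent of the presentation and unchanged on passing to a subgroup of finite index.

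At the two extremes the answer is known. Hatcher and Vogtmann proved an exponential upper bound for $Aut(F_n)$ and $Out(F_n)$ \cite{HV}. This is sharp for $n\geq 3$, by work of Bridson--Vogtmann and Handel--Mosher \cite{BV95,HM,BV12}. The Dehn function of $GL(n,\Z)$ is also at most exponential \cite{Gro,Leu}. It is exponential for $n=3$ \cite{Eps} and quadratic for $n\geq4$ \cite{You,LY}.

For a general graph, Day showed that $Out(\AG)$ is finitely presented \cite{DayPeak}. Charney, Stambaugh and Vogtmann built a contractible cube complex $K_\Gamma$ on which the untwisted subgroup $\UG$ acts properly and cocompactly \cite{CSV}, and Millard and Vogtmann compared the dimension of $K_\Gamma$ with the ranks of abelian subgroups of $\UG$ \cite{MV}. The Dehn function of $\UG$ measures how efficiently loops in $K_\Gamma$ can be contracted. Day and Wade decomposed $Out(\AG)$ as an iterated extension of simpler groups \cite{DW}. This does not by itself give an exponential bound, since the Dehn function can increase exponentially in a single extension, and the number of extensions grows with $\Gamma$.

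Our main result, Theorem~\ref{main}, is that {\em for every graph $\Gamma$ the Dehn functions of $Aut(\AG)$, $Out(\AG)$ and $\UG$ are at most exponential.} To prove it we measure an automorphism by its {\em norm}, the maximal length of the image of a generator under it or its inverse. We show that a loop whose length and norms are at most $R$ can be filled by a disc whose area and norms are polynomial in $R$. We call groups with this property {\em tame}. Tameness implies an exponential isoperimetric inequality and, unlike that inequality, it is preserved by extensions. We prove it for automorphism groups of free products by folding trees, and then construct a series for $Out(\AG)$ in which the norm on each quotient can be identified.

The bound is sharp as soon as some suitable subgraph separates $\Gamma$ into enough pieces (Theorem~\ref{lower}). This applies, for instance, to every tree with a vertex of valence at least five. The argument also determines the Dehn function of the pure symmetric automorphism group of $F_n$, also known as the McCool group or the pure loop braid group: it is exponential for $n\geq 4$ (Corollary~\ref{mccool}). In contrast with pure braid groups, these groups are therefore not automatic. Finally, Bridson and Vogtmann ask for the higher-dimensional isoperimetric functions of $Out(F_n)$ \cite{BV06}. We show that the homological ones are superpolynomial for cycles of dimension $1,\ldots,\lfloor (n-1)/2\rfloor$ (Theorem~\ref{higher}), whereas those of $GL(n,\Z)$ are Euclidean below the rank \cite{LY}.

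We do not determine the Dehn function for every $\Gamma$. When the condition of Theorem~\ref{lower} fails it may be exponential or polynomial, and we prove only the upper bound.

Several of our tools come from earlier work. The series we use is a variant of that in \cite{DW}, and is built from the restriction and projection maps of \cite{CCV,ChVo}. Folding is due to Stallings \cite{Sta}, and to Bestvina and Feighn for group actions on trees \cite{BF}. Filling functions with weights have been used in polynomially bounded cohomology \cite{JOR}. The loops in our lower bounds are modeled on those of \cite{BV95}, the projection to a subtree follows \cite{HM,BV12}, and maps to automorphism groups of free products of finite groups were used by Guirardel and Sale \cite{GS}. Gongopadhyay and Kundu \cite{GK} have studied the Dehn function of the palindromic automorphism group, which is closely related to the Coxeter group examples in Corollary~\ref{mccool}.

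Section~\ref{basics} fixes notation for RAAGs. Section~\ref{tame} introduces tame groups and their closure properties, and Section~\ref{folding} treats free products. The upper bound is proved in Section~\ref{upper} and the lower bound in Section~\ref{sec:lower}. Section~\ref{examples} contains examples, and Section~\ref{sec:higher} deals with higher-dimensional cycles.

\section{Right-Angled Artin Groups and their automorphisms}\label{basics}

Let $V$ be the vertex set of $\Gamma$. We identify a subset $\Delta\subseteq V$ with the subgraph it induces. It generates a subgroup $A_\Delta$, and killing the other vertices gives a retraction $\AG\to A_\Delta$ which does not increase word length $|\cdot|$. We write $lk(v)$ for the set of neighbors of $v$ and put $st(v)=lk(v)\cup\{v\}$. The centralizer of $A_\Delta$ is generated by $\bigcap_{v\in \Delta}st(v)$ \cite{Ser}. We write $\ad_g$ for conjugation by $g$.

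\begin{lem}\label{short} If $|ava\inv|\leq R$ for all $v\in\Delta$, then $a=a'c$ where $c$ centralizes $A_\Delta$ and $|a'|\leq |\Delta|R$.
\end{lem}

\begin{proof} Write $a=a_vc_v$, where $c_v$ is the longest suffix of $a$ lying in $A_{st(v)}$. Then $a_vva_v\inv$ is reduced, so $|a_v|\leq R$. Let $a'$ be the shortest prefix of $a$ having every $a_v$ as a prefix. Then $|a'|\leq\sum|a_v|$, and $(a')\inv a$ is a suffix of every $c_v$.
\end{proof}

\subsection{Automorphisms of RAAGs}
Write $x\leq y$ if $lk(x)\subseteq st(y)$. If $x\leq y$ and $x\neq y$, the maps $x\mapsto xy$ and $x\mapsto yx$ that fix the other generators are automorphisms, called {\em transvections} of $x$ by $y$. They are {\em twists} if $x$ and $y$ are adjacent, and {\em folds} otherwise.

For a connected set $P\subseteq V$, let $\partial P$ be the set of vertices outside $P$ that have a neighbor in $P$. If $h\in A_{V-P}$ centralizes $A_{\partial P}$, let $\gamma_P(h)$ be the automorphism sending $p\mapsto hph\inv$ for $p\in P$ and fixing the other generators. A component $P$ of $\Gamma-st(y)$ is called a {\em $y$-component}, and $\gamma_P(y)$ is then a {\em partial conjugation}. The product of $\gamma_P(y)$ over all $y$-components is $\ad_y$.

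By \cite{Lau,Ser}, $Aut(\AG)$ is generated by transvections, partial conjugations, inversions of generators and graph automorphisms. The {\em untwisted subgroup} $\UG\leq Out(\AG)$ is generated by all of these except the twists. We also need the following.

\begin{thm}[\cite{DaySymp}]\label{torelli} The kernel $IA_\Gamma$ of the action of $Aut(\AG)$ on $H_1(\AG)$ is generated by partial conjugations and the maps $x\mapsto x[y,y']$, where $x,y,y'$ are distinct and $x\leq y,y'$.
\end{thm}

\section{Norms and tame groups}\label{tame}

A {\em norm} on a group $M$ is a function $\omega\colon M\to[1,\infty)$ with $\omega(g\inv)=\omega(g)$ and $\omega(gh)\leq\omega(g)\omega(h)$. Subgroups carry the restricted norm. Quotients carry the {\em quotient norm}, the infimum over a coset.

We write $\poly(R)$ for any quantity bounded by $(2R)^C$. Here and below $C$ denotes a constant depending only on the groups and complexes involved. Two norms $\omega,\omega'$ are {\em equivalent} if $\omega\leq\poly(\omega')$ and $\omega'\leq\poly(\omega)$.

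A RAAG or a finitely generated abelian group has the {\em length norm} $1+|g|$. For $\phi\in Aut(\AG)$ we set
\[
\|\phi\|=\max_{v\in V}|\phi(v)|,\qquad \omega(\phi)=\max(\|\phi\|,\|\phi\inv\|),
\]
and we give $Out(\AG)$ the quotient norm. The group $Inn(\AG)$ is a RAAG, and by Lemma~\ref{short} its restricted norm is equivalent to its length norm.

Suppose $M$ acts on a complex with finitely many orbits of cells, and fix a representative of each orbit. The {\em height} of a cell $\sigma$ is the infimum of $\omega(g)$ over those $g$ for which $g\inv\sigma$ is a representative. An edge path or a van Kampen diagram has {\em size} at most $R$ if it has at most $R$ cells, all of height at most $R$. The size of a word is the size of its path in the Cayley graph.

\begin{definition} A finitely generated normed group $M$ is {\em tamely generated} if every $g$ is represented by a word of size $\poly(\omega(g))$. It is {\em tame} if, in addition, it is finitely presented and every loop of size $R$ in its Cayley complex bounds a diagram of size $\poly(R)$.
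\end{definition}

Equivariant cellular maps between cocompact complexes increase sizes by at most a bounded factor. So the Cayley complex can be replaced by any simply connected complex with a free cocompact action. In particular tameness does not depend on the presentation, and it is unchanged on passing to a subgroup of finite index or to an equivalent norm. RAAGs and finitely generated abelian groups are tame for the length norm, since they satisfy a quadratic isoperimetric inequality.

A word of length $\ell$ has size at most $C^\ell$, which gives the following.

\begin{lem}\label{expo} The Dehn function of a tame group is at most exponential.\qed
\end{lem}

\subsection{Closure properties}
The next proposition is a quantitative form of Brown's criterion for finite presentability \cite{Bro}.

\begin{prop}\label{action} Let a finitely generated normed group $M$ act on a simply connected combinatorial complex $K$ with finitely many orbits of cells, so that the stabilizer of a cell fixes it pointwise. Fix a vertex $o$ and, for each generator $s$, a path from $o$ to $so$, so that every word determines a path in $K$. Suppose that
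\begin{enumerate}
\item vertex stabilizers are tame and edge stabilizers are tamely generated,
\item each vertex $go$ is joined to $o$ by a path of size $\poly(\omega(g))$, and
\item the loop determined by a null word of size $R$ bounds a diagram in $K$ of size $\poly(R)$.
\end{enumerate}
Then $M$ is tame.
\end{prop}

\begin{proof} We build a complex $X$ with a free cocompact action and an equivariant map $X\to K$. Over each representative vertex $v$ put a Cayley complex $X_v$ of its stabilizer, and extend equivariantly. Over each edge $e$ put $X_e\times[0,1]$, where $X_e$ is a Cayley graph of the stabilizer, attached at its ends by equivariant cellular maps. For each representative $2$-cell of $K$, choose a loop lifting its boundary and attach a free orbit of $2$-cells along the translates of this loop.

A cell of $K$ of height $R$ has a lift of height at most $CR$. Translating to a representative and using (1), we see that two vertices of height at most $R$ in one $X_v$ or $X_e$ are joined there by a path of size $\poly(R)$. Likewise a loop of size $R$ in $X_v$ bounds a diagram there of size $\poly(R)$.

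Lift a path given by (2) one edge at a time, and join consecutive lifts inside the $X_v$. This shows that $M$ is tamely generated.

Now let $w$ be a loop in $X$ and let $D$ be a diagram bounded by its image in $K$. Choose a lift of each $2$-cell of $D$, of height as above. Each of the two sides of an edge $e$ of $D$ supplies a lift of $e$, coming from a $2$-cell or from $w$. Join these two lifts by a strip $\alpha\times[0,1]$, where $\alpha$ is a path in $X_e$. What remains is one loop in $X_v$ for each vertex $v$ of $D$, and we fill it there. Thus $X$ is simply connected. If $w$ comes from a null word of size $R$, then by (3) and the previous estimates each piece has size $\poly(R)$, and there are $\poly(R)$ pieces.
\end{proof}

\begin{cor}\label{extension} Let $N$ be a normal subgroup of a normed group $M$.
\begin{enumerate}
\item If $N$ and $M/N$ are tame, then $M$ is tame.
\item If $M$ is tame and $N$ is tamely generated, then $M/N$ is tame.
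\end{enumerate}
\end{cor}

\begin{proof} For (1), apply Proposition~\ref{action} to the Cayley complex of $M/N$. For (2), include generators of $N$ among those of $M$. Paths of polynomial size project to paths of polynomial size. Given a loop of size $R$ in $M/N$, lift each edge to an edge of height at most $CR$, and join consecutive lifts by paths of size $\poly(R)$ in cosets of $N$. Fill the resulting loop in $M$ and project.
\end{proof}

The following is the usual proof of the exponential bound for $SL(k,\Z)$ (see \cite{Gro,Leu}), with the norms recorded.

\begin{lem}\label{SL} $SL(k,\Z)$ is tame for the norm $\omega(g)=\max(\|g\|,\|g\inv\|)$, where $\|\cdot\|$ is the operator norm.
\end{lem}

\begin{proof} Let $X=SL(k,\R)/SO(k)$, with base point $o$. The distance $d(o,go)$ is comparable to $\log\omega(g)$. Choose a Siegel set $\mathfrak S$ whose translates cover $X$, and a Siegel set $\mathfrak S'$ with strictly larger parameters. By Siegel's theorem the set $F=\{g\in SL(k,\Z): g\mathfrak S'\cap\mathfrak S'\neq\emptyset\}$ is finite \cite{Bor}. Take a finite presentation whose generators include $F$ and whose relators include all relations of length at most three.

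Label each $x\in X$ by an element $g_x$ with $x\in g_x\mathfrak S$. The diagonal Siegel coordinates of $g_x\inv x$ are comparable to the successive minima of the lattice corresponding to $x$. So if $d(o,x)\leq C\log R$, they lie between $1/\poly(R)$ and $\poly(R)$. Hence $\omega(g_x)\leq\poly(R)$, and $g_x\mathfrak S'$ contains a ball of radius $1/\poly(R)$ about $x$. Labels of points this close together differ by an element of $F$.

Reading labels along the geodesic from $o$ to $go$, at this mesh, shows that the group is tamely generated. A loop of size $R$ gives a piecewise geodesic loop of length at most $CR$ in the ball of radius $C\log R$ about $o$. Since $X$ is non-positively curved, the cone on this loop can be triangulated at the required mesh with $\poly(R)$ triangles. The labels give a diagram of size $\poly(R)$. Along each geodesic side the labels stay a bounded distance from the corresponding edge of the original loop, so an annulus of size $\poly(R)$ completes the filling.
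\end{proof}

\section{Folding and the spine of a free product}\label{folding}

Let $H=G_1*\cdots*G_k*F_m$, where the $G_i$ are non-trivial RAAGs and $F_m$ has basis $x_1,\ldots,x_m$. Then $H$ is a RAAG, and we let $\Sigma$ be its standard generating set. Let $Aut_c(H)$ be the group of automorphisms that restrict to a conjugation on each $G_i$, and let $Out_c(H)$ be its image in $Out(H)$. By a theorem of Fouxe-Rabinovitch \cite{FR}, $Aut_c(H)$ is generated by $Aut(F_m)$, the transvections of the $x_j$ by elements of $\Sigma$, and the maps that conjugate one $G_i$ by an element of $\Sigma$. In this section we prove that these groups are tame. We may assume that there are at least two factors among the $G_i$ and $\langle x_j\rangle$, since otherwise $Out_c(H)$ is finite.

\subsection{The spine}
By a {\em tree} we mean a simplicial tree with a cocompact action of $H$, without inversions, in which edge stabilizers are trivial and the non-trivial vertex stabilizers are exactly the conjugates of the $G_i$. A vertex is {\em free} if its stabilizer is trivial. The {\em core} $c(T)$ is the minimal invariant subtree of $T$, with free vertices of valence two erased.

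Cores, up to equivariant isomorphism, form a poset under collapsing orbits of edges. Its realization $K$ is the {\em spine}. An automorphism $\phi$ sends $T$ to the tree $\phi T$ on which $h$ acts as $\phi\inv(h)$ does on $T$. We use the following results of Guirardel and Levitt \cite{GL}. The spine is contractible, and $Out_c(H)$ acts on it cocompactly. The stabilizer of $T$ has a subgroup of finite index
\[
\prod_i G_i^{d_i}/Z(G_i),
\]
where $d_i$ is the valence in $T/H$ of the vertex carrying $G_i$, and the center $Z(G_i)$ is embedded diagonally. An element of this subgroup is given by a choice of $a_e\in G_i$ for each half-edge $e$ at that vertex. It acts on reduced loops in the graph of groups $T/H$ by replacing an entry $g\in G_i$ between half-edges $e$ and $e'$ with $a_e\inv g a_{e'}$.

\begin{lem}\label{stabs} Stabilizers of simplices of $K$ are tame.
\end{lem}

\begin{proof} A tree has finitely many collapses, so the stabilizer of a simplex has finite index in the stabilizer of its largest tree. The displayed group is a RAAG, so it suffices to compare its norm with its length norm. The norm is at most linear in the length. Conversely, each turn $(e,1,e')$ with $e\neq e'$, and each turn $(e,s,e)$ with $s$ a generator of $G_i$, occurs in some fixed cyclically reduced loop. An element of norm $R$ sends that loop to a conjugacy class of length at most $CR$. So $a_e\inv a_{e'}$ and $a_e\inv sa_e$ have length at most $CR$. By Lemma~\ref{short}, all the $a_e$ have length at most $CR$ after multiplying them by one central element.
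\end{proof}

A simplex of $K$ has height at most $C$ times the height of its largest tree, again because there are finitely many collapses. So it suffices to control the heights of vertices.

\subsection{Folds}
Consider the graph of groups with a free central vertex, $m$ loops, and $k$ edges leading to vertices that carry the $G_i$. Let $T_0$ be its Bass--Serre tree, with each of these {\em natural} edges subdivided into five. Let $o$ be the standard lift of the central vertex. A {\em tree over $T_0$} is a tree $T$ together with an equivariant simplicial map $f\colon T\to T_0$ that sends edges to edges.

Suppose distinct edges $e_1,e_2$ of $T$ share a vertex and have the same image. They lie in different orbits, since $T_0$ has trivial edge stabilizers. Identifying $he_1$ with $he_2$ for all $h\in H$ is a {\em fold} of $T$ (not to be confused with the automorphisms of that name). It produces a tree over $T_0$ with one orbit of edges fewer. If no fold is possible then $f$ is an isomorphism. So if $T$ has $N$ orbits of edges, every maximal sequence of folds reaches $T_0$ in fewer than $N$ steps.

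Collapsing at most four orbits of edges in a tree over $T_0$ always gives a tree. Indeed, in $T_0$, and hence in $T$, hyperbolic elements have translation length at least five and distinct non-free vertices are at distance at least five. So a connected subgraph of $T/H$ with at most four edges has no circuit and at most one non-free vertex.

If $T\to T'$ folds $e_1$ with $e_2$, then collapsing the orbits of $e_1$ and $e_2$ in $T$ gives the same tree as collapsing the orbit of their image in $T'$. Taking cores, we obtain a path of length at most two from $c(T)$ to $c(T')$. Thus a sequence of folds determines a {\em folding path} in $K$.

Fix a representative of each orbit of edges of $T_0$, on the standard natural edges at $o$. For an edge $e$ of a tree over $T_0$, define $\pos(e)\in H$ to be the element that carries a representative to $f(e)$. Then $\pos(he)=h\pos(e)$.

\begin{definition} A tree $T$ over $T_0$ is {\em $R$-short} if it has at most $R$ orbits of edges and there is an edge $\epsilon$ with the following property. The convex hull $D$ of the edges $\epsilon$ and $s\epsilon$, for $s\in\Sigma$, has at most $R$ edges, and $|\pos(e)|\leq R$ for each of them.
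\end{definition}

A fold of an $R$-short tree is $R$-short, since the image of $D$ contains the new convex hull.

\begin{lem}\label{height} If $T$ is $R$-short, then $c(T)$ has height $\poly(R)$.
\end{lem}

\begin{proof} Replacing $T$ by the invariant subtree $HD$ does not change the core. For edges $e,e'$ at a common vertex, call $\pos(e)\inv\pos(e')$ the {\em turn} between them. Turns are invariant under $H$.

First we bound the turns at a free vertex $v$. The translates $hD$ and $hsD$ share the edge $hs\epsilon$, so any two translates of $D$ are connected by a chain in which consecutive members share an edge. A translate that meets two components of $T-v$ contains the two corresponding edges at $v$. Hence any two edges at $v$ are connected by a sequence of edges at $v$ in which consecutive terms lie in one translate of $D$. Consecutive terms have a turn of length at most $2R$, and $v$ has valence at most $2R$. So all turns at $v$ have length at most $4R^2$.

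Next lift a maximal tree of $T/H$ to a subtree $D'$ containing $\epsilon$, and choose a lift of each remaining edge with its initial vertex in $D'$. Such an edge $e$ ends at $y_ew$, for some vertex $w\in D'$ and some $y_e\in H$. The stabilizer of a non-free vertex of $T_0$ is transitive on the edges at that vertex. So we can make these choices in such a way that, at each non-free vertex of $D'$, all the chosen edges and all the edges $y_e\inv e$ have the same image in $T_0$. The turns between them are then trivial.

Working outward from $\epsilon$, we find that every chosen edge has $|\pos(e)|\leq\poly(R)$, that $|y_e|\leq \poly(R)$, and that the non-free vertices of $D'$ have stabilizers $g_iG_ig_i\inv$ with $|g_i|\leq\poly(R)$. By Bass--Serre theory there is $\psi\in Aut_c(H)$ that conjugates $G_i$ by $g_i$ and sends the $x_j$ to the $y_e$. We have $\|\psi\|\leq\poly(R)$. The tree $\psi\inv c(T)$ comes from a graph of groups with the standard marking given by a maximal tree, so it belongs to a fixed finite set.

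It remains to bound $\|\psi\inv\|$. For $s\in\Sigma$, write each edge of the geodesic from $\epsilon$ to $s\epsilon$ as $he'$ with $e'$ a chosen edge. Comparing positions gives $|h|\leq\poly(R)$. Consecutive elements $h$ differ by a product of at most two of the $y_e^{\pm1}$ and at most one element $g_iag_i\inv$ with $a\in G_i$. All the other terms in this relation have length $\poly(R)$, so $|a|\leq\poly(R)$. The first $h$ is $1$ and the last is $s$. Thus $s$ is a product of $\poly(R)$ elements of $\psi(\Sigma)^{\pm1}$.
\end{proof}

\begin{lem}\label{grid} If $T$ is $R$-short, then any two folding paths from $c(T)$ to $c(T_0)$ that start with $T$ have size $\poly(R)$, and together bound a diagram of size $\poly(R)$.
\end{lem}

\begin{proof} Let $T_{ij}$ be the quotient of $T$ obtained by making the first $i$ identifications of one sequence and the first $j$ of the other. Then $T_{i+1,j}$ is obtained from $T_{ij}$ by identifying two adjacent edges with the same image in $T_0$, so it is either $T_{ij}$ or a fold of it. The same holds for $T_{i,j+1}$. The $T_{ij}$ form a grid with at most $R^2$ squares, whose last row and last column are constant at $T_0$.

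A square of the grid involves at most four orbits of edges of $T_{ij}$. Collapsing all of them gives a common collapse of the trees at the four corners and of the trees in the middle of the four sides. So the square is filled in $K$ by at most eight triangles. Every $T_{ij}$ is $R$-short, so Lemma~\ref{height} bounds the heights.
\end{proof}

\begin{thm}\label{FRtame} The groups $Out_c(H)$ and $Aut_c(H)$ are tame.
\end{thm}

\begin{proof} Since $Inn(H)$ is tame, by Corollary~\ref{extension} it suffices to treat $Out_c(H)$. We apply Proposition~\ref{action} to $K$. Condition (1) is Lemma~\ref{stabs}.

For $\phi\in Aut_c(H)$ there is an equivariant map $f_\phi\colon\phi T_0\to T_0$ that sends $o$ to $o$ and is injective on natural edges. Subdividing the natural edges of $\phi T_0$ at the preimages of vertices gives a tree $T_\phi$ over $T_0$. Each standard natural edge maps to a path with at most $C\|\phi\|$ edges, whose positions have length at most $C\|\phi\|$. The hull $D$ is covered by at most $C\|\phi\inv\|$ translates of these natural edges, by elements $\phi(g)$ with $|g|\leq C\|\phi\inv\|$. So $T_\phi$ is $\poly(\omega(\phi))$-short. Choose a folding path $c_\phi$ starting with $T_\phi$. By Lemma~\ref{grid} it has size $\poly(\omega(\phi))$, which is condition (2).

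Fix a finite generating set of $Aut_c(H)$ that includes the $\ad_g$ for $g\in\Sigma$. Since $Inn(H)$ is tamely generated, a null word of size $R$ in $Out_c(H)$ lifts, after inserting inner generators, to a null word of size $\poly(R)$ in $Aut_c(H)$. So for (3) it suffices to show the following. For each generator $s$, the paths $c_\phi$ and $c_{\phi s}$, together with the $\phi$-translate of the path chosen for $s$, bound a diagram of size $\poly(\omega(\phi))$.

Consider the composition
\[
\phi sT_0\xrightarrow{\ f_s\ }\phi T_0\xrightarrow{\ f_\phi\ }T_0.
\]
Subdividing natural edges gives a tree $T^+$ over $T_0$, which is $\poly(\omega(\phi))$-short by the same estimate. We fold it in two ways.

The map $f_s$ factors as a fixed finite sequence of folds of whole natural edges of $T_0$. Perform each of these gradually, starting from the common vertex. This folds $T^+$ onto $T_\phi$, and we continue along $c_\phi$. Up to subdivision, only finitely many trees occur in the first stage, and they are the $\phi$-translates of trees that depend only on $s$. So this stage is a path in the $\phi$-translate of a fixed finite subcomplex of $K$. Since $K$ is simply connected, it is homotopic to the $\phi$-translate of the path chosen for $s$ by a diagram of size $\poly(\omega(\phi))$.

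For the second way, first fold away all backtracking inside the natural edges of $T^+$. This leaves the core unchanged, and gives $T_{\phi s}$ with some finite trees attached. Perform the folds defining $c_{\phi s}$ on the subtree $T_{\phi s}$, and finally fold the attached trees into $T_0$. The resulting path in $K$ is $c_{\phi s}$.

Lemma~\ref{grid} now provides the required diagram.
\end{proof}

\section{The upper bound}\label{upper}

Let $\cG$ be either the subgroup of $Out(\AG)$ generated by all transvections and partial conjugations, or the subgroup generated by folds and partial conjugations. It has finite index in $Out(\AG)$ or in $\UG$ respectively. We treat the two cases together. In the second, all twists are to be omitted from what follows.

\subsection{Separators and a normal series}
For $S\subseteq V$, call a component $P$ of $\Gamma-S$ {\em full} if $\partial P=S$. Set
\[
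L_S=\{y\notin S: S\subseteq lk(y)\},\qquad Z_S=\{z\in S: S\subseteq st(z)\}.
\]
The centralizer of $A_S$ is generated by $L_S\cup Z_S$, and every vertex of $L_S$ lies in a full component.

\begin{definition} A set $S$, possibly empty, is a {\em separator} if $L_S\neq\emptyset$ and $\Gamma-S$ has at least two full components.
\end{definition}

If $P$ is a $y$-component then $\partial P$ is a separator, since $P$ and the component containing $y$ are both full.

\begin{lem}\label{sep} Let $S$ be a separator and $y\notin S$. Then no $x\in S$ satisfies $x\leq y$, and $S-st(y)$ lies in a single $y$-component.
\end{lem}

\begin{proof} Some full component does not contain $y$. It is connected, it is disjoint from $st(y)$, and it contains a neighbor of every vertex of $S$.
\end{proof}

Let $E_S\leq\cG$ be generated by the following elements, where $P$ runs over the full components of $\Gamma-S$ and $y$ runs over $(L_S\cup Z_S)-P$:
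\begin{itemize}
\item the automorphisms $\gamma_P(y)$, and
\item if $P=\{x\}$, the transvections of $x$ by $y$.
\end{itemize}
Each $\gamma_P(y)$ is a product of partial conjugations by $y$. Every fold and every partial conjugation is a generator of some $E_S$.

Call an automorphism {\em $S$-local} if it preserves $A_S$ and preserves $A_{P\cup S}$ for every component $P$ of $\Gamma-S$.

\begin{lem}\label{local} Let $S$ be a separator. Modulo inner automorphisms, each transvection or partial conjugation in $\cG$ is a product of such generators and their inverses, each of which is either $S$-local, or moves a single component $P$ of $\Gamma-S$ and is a generator of $E_{\partial P}$.
\end{lem}

\begin{proof} Consider a transvection of $x$ by $y$. If $x\in S$ then $y\in S$ by Lemma~\ref{sep}, so it is $S$-local. If $x$ lies in a component $P$ and $y\in P\cup S$, it is again $S$-local. Otherwise $lk(x)\subseteq lk(y)$ forces $P=\{x\}$, and the transvection is a generator of $E_{\partial P}$.

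Now consider a partial conjugation $\gamma_Q(y)$. It is $S$-local if $y\in S$. If $y\notin S$, then at most one $y$-component meets $S$. The product over all $y$-components is inner, so we may assume $Q\cap S=\emptyset$. Then $Q$ lies in a component $P$ of $\Gamma-S$. If $y\in P$ then $\gamma_Q(y)$ is $S$-local, and otherwise $Q=P$.
\end{proof}

List the separators as $S_1,\ldots,S_r$ in order of non-decreasing cardinality. Let $N_j$ be generated by $E_{S_1},\ldots,E_{S_j}$, and put $N_0=1$.

\begin{prop}\label{normal} Each $N_j$ is normal in $\cG$.
\end{prop}

\begin{proof} Assume that $N_{j-1}$ is normal and put $S=S_j$. The factors of the second kind in Lemma~\ref{local} lie in $N_j$. So it suffices to show that an $S$-local generator $\phi^{\pm1}$ conjugates $E_S$ into itself.

For a full component $P$, the automorphism $\phi$ preserves $A_{P\cup S}$, $A_{V-P}$ and the centralizer of $A_S$. So it preserves $A_{(L_S\cup Z_S)-P}$, and for $h$ in this group
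\[
\phi\,\gamma_P(h)\,\phi\inv=\gamma_P(\phi(h))\in E_S.
\]
If $P=\{x\}$, then $\phi(x)$ is $x$ or $xz^{\pm1}$ with $z\in Z_S$. So $\phi$ conjugates the map $x\mapsto xh$ to the map $x\mapsto x\phi(h)$, and similarly on the left. An untwisted generator $\phi$ preserves $A_{L_S-x}$, so no twists arise in the untwisted case.
\end{proof}

We will show that each $N_j/N_{j-1}$ is tame for its quotient norm. For the next two subsections fix $S=S_j$ and write $L=L_S$ and $Z=Z_S$. The separators $S_1,\ldots,S_{j-1}$ will be called {\em earlier}. No earlier separator contains $S$, and every separator strictly contained in an earlier one or in $S$ is earlier.

\subsection{The free product associated to a separator}\label{theta}
Let $P_1,\ldots,P_q$ be the full components of $\Gamma-S$ with at least two vertices, and let $X\subseteq L$ be the set of vertices that are full components by themselves. Write $F_X$ for the free group $A_X$ and put $G_i=A_{L\cap P_i}$, which may be trivial. Then
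\[
H=A_{P_1}*\cdots*A_{P_q}*F_X\quad\text{contains}\quad A_L=G_1*\cdots*G_q*F_X,
\]
and there is a retraction $\rho\colon H\to A_L$.

By Lemma~\ref{local}, $\cG$ preserves the conjugacy class of the subgroup generated by $S$ and the full components. By Lemma~\ref{sep}, it preserves the normal closure of $S$. Restricting to that subgroup and then killing $S$ gives a homomorphism
\[
\cG\to Out(H),
\]
whose image preserves the conjugacy class of each $A_{P_i}$. The image of the class of $\phi$ is represented by $\phi|_H$ followed by the retraction $\AG\to H$. This representative has $\|\cdot\|$ at most $\|\phi\|$.

Let $\cM$ be the group of tuples $(\phi,h_1,\ldots,h_q)$, where $\phi\in Aut(A_L)$ has determinant one on $H_1(A_L)$, $h_i\in A_L$, and $\phi$ agrees with $\ad_{h_i}$ on $G_i$. We regard it as a subgroup of $Aut(A_L*\langle t_1,\ldots,t_q\rangle)$, acting by $t_i\mapsto h_it_i$. This defines its multiplication and its norm. Let $\cI$ be the normal subgroup consisting of the tuples $(\ad_g,gz_1,\ldots,gz_q)$ with $g\in A_L$ and $z_i\in Z(G_i)$.

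\begin{lem}\label{Mtame} The group $\cM/\cI$ is tame.
\end{lem}

\begin{proof} Forgetting the $h_i$ maps $\cM$ onto a subgroup of finite index in $Aut_c(A_L)$, taken with respect to the non-trivial $G_i$. By Lemma~\ref{short} the $h_i$ can be chosen of length at most $C\|\phi\|$, so the quotient norm is equivalent to the usual one. The kernel is the product of the centralizers of the $G_i$ in $A_L$, which is a RAAG with its length norm. So $\cM$ is tame by Theorem~\ref{FRtame} and Corollary~\ref{extension}. In the same way $\cI$ is an extension of $Inn(A_L)$ by a free abelian group with its length norm, so it is tame. Now use Corollary~\ref{extension}(2).
\end{proof}

A tuple $\mu\in\cM$ defines an automorphism $\iota(\mu)$ of $\AG$. It acts as $\phi$ on $X$, conjugates $P_i$ by $h_i$, and fixes all other vertices. The map $\iota$ is a homomorphism, and $\omega(\iota(\mu))\leq\poly(\omega(\mu))$.

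The image of $\iota$ lies in $N_j$. Indeed, by the theorem of Fouxe-Rabinovitch it is generated by elements of $E_S$ and by the maps conjugating $P_i$ by a vertex $y\in L\cap P_i$. (An even product of inversions of $X$ is a product of transvections.) We denote the last of these maps by $\gamma_{P_i}(y)$ too. Modulo $\ad_y$, it is the product of the $\gamma_P(y)\inv$ over all other components $P$ of $\Gamma-S$.

Define commuting abelian subgroups of $N_j$ by
\[
Y=\big\langle \gamma_{P_i}(y): y\in Z,\text{ or $y\in L\cap P_i$ is central in $G_i$}\big\rangle,\qquad
Y'=\langle x\mapsto xz: x\in X,\ z\in Z\rangle.
\]

\begin{prop}\label{FRlayer} There is a surjective homomorphism $\theta\colon N_j\to\cM/\cI$ with kernel $N_{j-1}YY'$. The quotient norm on $N_j/\ker\theta$ is equivalent to the norm on $\cM/\cI$.
\end{prop}

\begin{proof} Let $\cA$ be the group of $\psi\in Aut(H)$ with the following two properties. First, $\psi$ preserves $A_L$ and has determinant one on $H_1(A_L)$. Second, $\psi$ restricts on each $A_{P_i}$ to $\ad_{h_i}\alpha_i$, where $h_i\in A_L$ and $\alpha_i$ is an automorphism of $A_{P_i}$ fixing $G_i$ pointwise. Since $A_{P_i}$ is its own normalizer in $H$, the element $h_i$ is determined up to $Z(G_i)$. Thus $\psi\mapsto(\psi|_{A_L},h_1,\ldots,h_q)$ is a homomorphism $\cA\to\cM/\cI$.

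If $\ad_g\in\cA$ then $g\in A_L$. For $q\geq2$ this holds because $g\in A_LA_{P_1}\cap A_LA_{P_2}=A_L$. For $q\leq1$ it holds because $X\neq\emptyset$, which makes $A_L$ its own normalizer. So the homomorphism is defined on the image of $\cA$ in $Out(H)$.

The generators of $E_S$ induce elements of $\cA$. We claim that each generator $\psi$ of $N_{j-1}$ induces, modulo inner automorphisms, an element of $\cA$ whose tuple is trivial. Say that $\psi$ moves $P$ using the vertex $y$, where $\partial P$ is earlier. Recall that $\partial P\subseteq st(y)$.

\begin{itemize}
\item Suppose $P\cap S=\emptyset$, so that $P$ lies in a component $Q$ of $\Gamma-S$. Then $P\cap L=\emptyset$, since otherwise $S\subseteq\partial P$. If $y\in Q\cup S$, then $\psi$ induces the identity or a map $\alpha_i$. If not, then $P=Q$ is not full and $\psi$ induces the identity.
\item Suppose $P$ meets $S$ and $y\in S$. Then $\psi$ becomes trivial when $S$ is killed.
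\item Suppose $P$ meets $S$ and $y\notin S$. Then $\psi=\gamma_P(y)$ by Lemma~\ref{sep}. Every vertex of $L$ has a neighbor in $P$, so $L\subseteq P\cup st(y)$. A full component not containing $y$ misses $\partial P$ and has a neighbor in $P$, so it lies in $P$. There is such a component, so $S\subseteq P\cup st(y)$. Hence $\ad_y\inv\psi$ fixes $S$, $L$ and all full components not containing $y$. It therefore induces the identity or a map $\alpha_i$.
\end{itemize}

This proves the claim and defines $\theta$. The composition $\theta\iota$ is the quotient map $\cM\to\cM/\cI$.

Let $B$ be generated by $Y'$ and the $\gamma_{P_i}(z)$ with $z\in Z$. Then $\theta(B)=1$. Since $Z$ commutes with $L$, the group $\iota(\cM)$ normalizes $B$. So $N_j=N_{j-1}B\,\iota(\cM)$, and $\ker\theta=N_{j-1}B\,\iota(\cI)$. Modulo $\ad_g$, the element $\iota(\ad_g,g,\ldots,g)$ conjugates the components that are not full by $g\inv$, so it lies in $N_{j-1}$. Hence $\ker\theta=N_{j-1}YY'$.

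The map $\iota$ bounds the quotient norm from above. For the reverse bound, let $\Phi\in N_j$ have norm $R$. Its image in $Out(H)$ has a representative $\psi_1=\ad_g\psi$ with $\|\psi_1\|\leq R$ and $\psi\in\cA$. Replacing $\psi$ by $\ad_{\rho(g)}\psi$, we may assume $\rho(g)=1$. Then $\psi|_{A_L}=\rho\psi_1|_{A_L}$ sends generators to words of length at most $R$.

If $G_i\neq1$, Lemma~\ref{short} lets us choose $|h_i|\leq CR$. If $G_i=1$, note that $\psi_1(A_{P_i})$ is the conjugate of $A_{P_i}$ by $gh_i$. By the normal form in a free product, $gh_i\in wA_{P_i}$ with $|w|\leq R$, and so $h_i=\rho(w)$ has length at most $R$.

Thus $\theta(\Phi)$ has a representative $\mu$ with $\|\mu\|\leq CR$, and likewise $\theta(\Phi\inv)$ has one, say $\mu'$. The product $\mu\mu'$ lies in $\cI$ and $\|\mu\mu'\|\leq \poly(R)$. By Lemma~\ref{short} its inverse satisfies the same bound, and hence so does $\mu\inv=\mu'(\mu\mu')\inv$.
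\end{proof}

\subsection{The abelian quotients}

\begin{prop}\label{ablayer} The quotient norms on the finitely generated abelian groups $N_{j-1}YY'/N_{j-1}Y$ and $N_{j-1}Y/N_{j-1}$ are equivalent to their length norms.
\end{prop}

\begin{proof} The norm of an element of $Y$ or $Y'$ is at most linear in its word length. For the reverse inequality it suffices to find, on each of the two quotients, a homomorphism to a rational vector space that has finite kernel and is bounded by a polynomial in the norm.

For the first quotient, use the action on $H_1(\AG)$. A vertex of $X$ has link $S$, so no generator of $N_{j-1}$ transvects it. A vertex $z\in Z$ admits no fold: if $z\leq w$ then $w\in S$ by Lemma~\ref{sep}, so $w\in st(z)$. Therefore no generator of $N_{j-1}$ transvects $z$ either. So $N_{j-1}Y$ fixes the classes of $X\cup Z$, and the coefficients of the $z\in Z$ in the images of the $x\in X$ give the required homomorphism.

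For the second quotient we use the Johnson homomorphism. Let $\mathfrak h=H_1(\AG;\Q)$, and let $\mathfrak n$ be the quotient of $\Lambda^2\mathfrak h$ by the elements $u\wedge v$ with $u,v$ adjacent. The rational Lie algebra of the two-step nilpotent quotient of $\AG$ is $\mathfrak h\oplus\mathfrak n$. An automorphism $\phi$ acts on it by $(a,0)\mapsto(\phi_*a,\kappa(\phi)(\phi_*a))$ for some $\kappa(\phi)\in Hom(\mathfrak h,\mathfrak n)$. We have
\[
\kappa(\phi\psi)=\kappa(\phi)+\phi_*\cdot\kappa(\psi),
\]
and the entries of $\kappa(\phi)$ are bounded by $\poly(\omega(\phi))$. Put
\[
p(y,P)=\kappa(\gamma_P(y))=\sum_{u\in P}u^*\otimes y\wedge u.
\]
Then $\kappa$ takes the value $\pm\frac12p(y,\{x\})$ on a transvection of $x$ by $y$.

The span $J$ of $\kappa(IA_\Gamma)$ is invariant under $Aut(\AG)$, so it contains all the values of $\kappa$ that we need. By Theorem~\ref{torelli} it is spanned by the $p(y,P)$, for $P$ a $y$-component, and by the $x^*\otimes y\wedge y'$ with $x,y,y'$ distinct and $x\leq y,y'$. Give $u^*\otimes v\wedge w$ the weight $v+w-u\in\Z^V$. Then $J$ is graded, and for $y\in V$ the part $J_y$ of weight $y$ has the $p(y,P)$ as a basis.

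Let $J'_y\subseteq J_y$ be spanned by $\kappa(\ad_y)$ and the $p(y,P)$ for which $\gamma_P(y)$ is a generator of an earlier $E_{S'}$. Let $\lambda_y\colon J\to J_y/J'_y$ be the projection. We claim that $\lambda_y$ is invariant under each transvection among the generators of $N_{j-1}$.

Say that $x$ is transvected by $y'$, so that $lk(x)$ is an earlier separator. The transvection acts on $J$ as $\exp(e)$, where $e$ is the derivation induced by the linear map that sends $x$ to $y'$ and the other vertices to zero. It suffices to show that $\lambda_ye=0$. Since $e$ shifts weights by $y'-x$, there are two cases to check.

If $y'=y$ we must evaluate $e$ on $J_x$. This space is spanned by $\kappa(\ad_x)$, which is sent to $\kappa(\ad_y)$, and by the $p(x,P)$ with $y\notin P$, which are sent to $p(y,P)$. The latter lie in $J'_y$ because $\partial P\subseteq lk(x)$ is earlier.

If $y'\neq y$ we must evaluate $e$ on $(y')^*\otimes y\wedge x$, where $y'\leq x$, $y'\leq y$ and $x\notin st(y)$. Then $x$ and $y'$ are not adjacent, so $lk(x)=lk(y')$. The result is $p(y,\{y'\})-p(y,\{x\})$, which lies in $J'_y$. This proves the claim.

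The other generators of $N_{j-1}Y$ act trivially on $\mathfrak h$. So $\lambda_y\kappa$ is a homomorphism on $N_{j-1}Y$, and it vanishes on $N_{j-1}$. Write an element of $Y$ as a product of commuting elements $a_y$, where $a_y$ is a product of partial conjugations by $y$. If every $\lambda_y\kappa$ vanishes on it, then $\kappa(a_y)\in J'_y$ for all $y$. Since $\kappa$ is injective on the group of partial conjugations by $y$, a non-zero power of each $a_y$ lies in $N_{j-1}$. So the sum of the $\lambda_y\kappa$ has finite kernel on $N_{j-1}Y/N_{j-1}$.
\end{proof}

\subsection{The exponential inequality}

\begin{thm}\label{main} For every finite simplicial graph $\Gamma$, the groups $Aut(\AG)$, $Out(\AG)$ and $\UG$ are tame. In particular their Dehn functions are at most exponential.
\end{thm}

\begin{proof} By Lemma~\ref{Mtame} and Propositions~\ref{FRlayer} and~\ref{ablayer}, each quotient in the series
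\[
N_{j-1}\ \trianglelefteq\ N_{j-1}Y\ \trianglelefteq\ N_{j-1}YY'\ \trianglelefteq\ N_j
\]
is tame. So $N_r$ is tame by Corollary~\ref{extension} and induction. In the untwisted case $\cG=N_r$.

In the other case, let $V_0$ be the set of vertices that admit no fold. The group $N_r$ is generated by all partial conjugations and all transvections of vertices outside $V_0$. If there is a twist of $x$ by $z$, then $z\in V_0$. Indeed, a fold of $z$ by $w$ would give $x\in lk(z)\subseteq lk(w)$, and then $w\in lk(x)\subseteq st(z)$, which is absurd. So $\cG$ preserves the span of $V_0$ in $H_1(\AG)$, and $N_r$ acts trivially on this span.

Let $T$ be the group generated by the twists of vertices of $V_0$. It sends each $x\in V_0$ into the abelian group generated by $\{z: st(x)\subseteq st(z)\}$. So it acts faithfully on the span of $V_0$, and its norm is equivalent to the matrix norm. Hence $\cG=N_r\rtimes T$, and the quotient norm on $T$ is also equivalent to the matrix norm.

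As a matrix group $T$ is block triangular, with diagonal blocks $SL(k,\Z)$ and with each entry above the blocks either arbitrary or always zero. It has a subnormal series whose quotients are the diagonal blocks and copies of $\Z$, one for each such arbitrary entry, all with their usual norms. So $T$ is tame by Lemma~\ref{SL} and Corollary~\ref{extension}, and therefore $\cG$ is tame.

Thus $Out(\AG)$ and $\UG$ are tame, and so is the extension $Aut(\AG)$ of $Out(\AG)$ by $Inn(\AG)$. The last statement is Lemma~\ref{expo}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Let $W=\Z/2*\cdots*\Z/2*F_m$. Trees and the spine $K_W$ are defined as in Section~\ref{folding}, with the groups $\Z/2$ in place of the $G_i$. The spine is contractible and $Out(W)$ acts on it \cite{GL}. We construct a map from $K_W$ to the plane that increases area by at most a bounded factor.

Fix a free subgroup $B\leq W$ of rank two, and two {\em markers} $\xi_1,\xi_2$. A marker is either an involution of $W$, or an element of infinite order with no non-trivial power in $B$. In a tree $T$, a marker determines its fixed vertex or the attracting end of its axis. Let $v_i$ be the projection of this vertex or end to the minimal $B$-invariant subtree $T_B$.

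The group $B$ acts freely on $T_B$, with quotient a graph $\Theta$ of rank two. Project the arc from $v_1$ to $v_2$ into $\Theta$, and close it up by a shortest path. This defines a class
\[
d(T)\in H_1(\Theta;\R)=H_1(B;\R)=\R^2.
\]

\begin{lem}\label{plane} For each $R$ there is a constant $C_R$ such that, for any set of vertices of $K_W$ of diameter at most $R$, the convex hull of its image under $d$ has area at most $C_R$.
\end{lem}

\begin{proof} For each $T$, choose a maximal tree in $\Theta$. This gives a basis $\beta(T)$ of $H_1(B;\Z)$. A cycle that crosses each edge of $\Theta$ at most $n$ times has coordinates at most $n$ in this basis.

A collapse $T\to T'$ sends $T_B$ onto $T'_B$ and $v_i$ to $v'_i$, and it induces a forest collapse $\Theta\to\Theta'$. So $\beta(T)$ has coordinates at most one in the basis $\beta(T')$. The change of basis is unimodular, so its inverse is also bounded. The difference $d(T)-d(T')$ is the difference of the two closing paths, so it has coordinates at most two in $\beta(T')$.

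It follows that if $T'$ is within distance $R$ of $T$, then the coordinates of $d(T')-d(T)$ in $\beta(T)$ are bounded in terms of $R$. Since $\beta(T)$ spans a parallelogram of area one, the lemma follows.
\end{proof}

For a separator $S$, let $m$ be the number of full components with one vertex, let $q$ be the number of other full components, and let $k\leq q$ be the number of the latter that meet $L_S$.

\begin{thm}\label{lower} Suppose that $\Gamma$ has a separator for which either
\begin{enumerate}
\item $m\geq2$ and $2m+q\geq6$, or
\item $k\geq3$ and $2m+q\geq5$.
\end{enumerate}
Then the Dehn functions of $Aut(\AG)$, $Out(\AG)$ and $\UG$ are exponential.
\end{thm}

\begin{proof} The upper bound is Theorem~\ref{main}. For the lower bound we use the notation of Section~\ref{theta}. Sending every vertex of $P_i$ to the generator of the $i$-th copy of $\Z/2$ gives a surjection $H\to W=(\Z/2)^{*q}*F_X$. Its kernel is preserved by the subgroup $\cG_0\leq\cG$ of finite index that acts trivially on $H_1(\AG;\Z/2)$. So we have a homomorphism $\cG_0\to Out(W)$.

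In case (1), choose $x_1,x_2\in X$ and put $\tilde B=B=\langle x_1,x_2\rangle$ and $b=x_1^2$. Let $\tau$ be the product of $x_1\mapsto x_1x_2^2$ and $x_2\mapsto x_2x_1^2$.

In case (2), number the $P_i$ so that there are vertices $y_i\in L\cap P_i$ for $i=1,2,3$. Put $\tilde B=\langle y_1,y_2,y_3\rangle$ and $b=(y_1y_2)^2$. Let $B\leq W$ be the free group generated by the images of $y_1y_2$ and $y_2y_3$, and let $\tau=\gamma_{P_3}(y_1y_2)\gamma_{P_1}(y_3y_2)$.

In both cases $\tau$ preserves $\tilde B$ and $B$, and acts on $H_1(B)$ by a matrix $\tau_*\in SL(2,\Z)$ of trace $6$.

Each $P_i$ not used so far gives a way of {\em pushing} by an element $u\in\tilde B$, namely $\gamma_{P_i}(u)$. As its marker we take the $i$-th involution. Each unused $x\in X$ gives two ways of pushing, $x\mapsto ux$ and $x\mapsto xu\inv$, with markers $x$ and $x\inv$ respectively. By hypothesis there are at least two ways in all. Choose two, $\pi_1$ and $\pi_2$, with markers $\xi_1$ and $\xi_2$. Then $\pi_1(u)$ commutes with $\pi_2(u')$, and $\tau\pi_i(u)\tau\inv=\pi_i(\tau(u))$. Therefore
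\[
w_\ell=\big[\,\tau^\ell\pi_1(b)\tau^{-\ell},\ \tau^{-\ell}\pi_2(b)\tau^\ell\,\big]
\]
is a null word of length $8\ell+4$ in $\tau$, $\pi_1(b)$ and $\pi_2(b)$. These three elements are untwisted and lie in $\cG_0$, and $w_\ell$ is already trivial in $Aut(\AG)$.

Let $T_0$ be the standard tree for $W$, with central vertex $o$. For $\Phi\in\cG_0$ put $d(\Phi)=d(\Phi T_0)$. Each prefix of $w_\ell$ has the form $\Phi=\pi_1(u_1)\pi_2(u_2)\tau^i$, where the images of $u_1$ and $u_2$ in $W$ lie in $B$. In the tree $\Phi T_0$ the marker $\xi_i$ projects to $u_i\inv o$. These two points have the same image in $\Theta$, so $d(\Phi)=[u_1]-[u_2]$. As we read $w_\ell$, the point $d(\Phi)$ therefore goes once around a parallelogram $\Pi_\ell$ with sides $\tau_*^\ell[b]$ and $\tau_*^{-\ell}[b]$. The eigenvectors of $\tau_*$ have irrational slope, so the area of $\Pi_\ell$ grows exponentially with $\ell$.

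Take a finite presentation of $\cG_0$ whose generators include $\tau$ and the $\pi_i(b)$, and a diagram for $w_\ell$. Triangulate each $2$-cell without adding vertices, and extend $d$ affinely. This maps the diagram to the plane, with its boundary going once around $\Pi_\ell$, so the image contains $\Pi_\ell$. By Lemma~\ref{plane} the image of each $2$-cell has bounded area. Hence the number of $2$-cells is exponential in $\ell$. The same argument applies to the preimage of $\cG_0$ in $Aut(\AG)$.
\end{proof}

\section{Examples}\label{examples}

\begin{example} If $\Gamma$ is discrete with $n\geq3$ vertices, the empty separator has $m=n$, and we recover the Dehn functions of $Aut(F_n)$ and $Out(F_n)$. The empty separator also satisfies (1) or (2) whenever $\Gamma$ has at least five components.
\end{example}

\begin{example} If $\Gamma$ is a tree and $v$ is not a leaf, then $\{v\}$ is a separator. Here $m$ is the number of leaves adjacent to $v$, and $k=q$ is the number of other neighbors. So the Dehn function is exponential whenever some vertex has valence at least five.

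It is also exponential if some vertex is adjacent to one leaf and three other vertices that are not leaves. This covers the tree with eight vertices in \cite[Section 6]{MV}, whose spine has dimension $10$ while its principal rank is $8$. Thus no way of reducing the dimension of that spine can produce a cocompact CAT(0) model for $\UG$.
\end{example}

\begin{example} If $\Gamma$ is complete there are no separators. The Dehn function is exponential for three vertices and quadratic for more. So the hypothesis of Theorem~\ref{lower} is not necessary, and the bound in Theorem~\ref{main} is not always attained.
\end{example}

The {\em pure symmetric automorphism group} $P\Sigma Aut(F_n)$ consists of the automorphisms that send each basis element $y_i$ to a conjugate of itself. Let $P\Sigma Out(F_n)$ be its image in $Out(F_n)$, and let $W_n$ be the free product of $n$ copies of $\Z/2$.

\begin{cor}\label{mccool} The Dehn function of $P\Sigma Aut(F_n)$ is exponential for $n\geq4$, and that of $P\Sigma Out(F_n)$ is exponential for $n\geq5$. In the same ranges, the Dehn functions of $Aut(W_n)$ and $Out(W_n)$ are at least exponential. In particular none of these groups is automatic or CAT(0).
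\end{cor}

\begin{proof} The upper bounds are Theorem~\ref{FRtame} with $G_i=\langle y_i\rangle$ and $m=0$.

For $n\geq5$, apply the argument for case (2) of Theorem~\ref{lower} to $P\Sigma Out(F_n)\to Out(W_n)$ and to $Out(W_n)$ itself, with $\pi_1$ and $\pi_2$ conjugating $y_4$ and $y_n$ respectively.

For $n\geq4$, fixing a new generator $y_{n+1}$ embeds $P\Sigma Aut(F_n)$ in $P\Sigma Out(F_{n+1})$, and $Aut(W_n)$ in $Out(W_{n+1})$. The image contains $\tau$ and $\pi_1(b)$. It also contains the class of $\pi_2(b)$, which conjugates $y_{n+1}$ by $b$, because this is the image of $\ad_b\inv$. So the same words $w_\ell$ can be used.

Automatic groups and CAT(0) groups satisfy a quadratic isoperimetric inequality, which gives the last statement.
\end{proof}

\section{Filling higher-dimensional cycles}\label{sec:higher}

Lemma~\ref{plane} can be applied to several subgroups at once. Let $K_n$ be the spine for $W=F_n$, on which $Out(F_n)$ acts properly and cocompactly. The {\em mass} of an integral simplicial chain is the sum of the absolute values of its coefficients.

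\begin{thm}\label{higher} Let $1\leq j\leq(n-1)/2$. There are constants $C,c>0$ such that, for all large $\ell$, there is a $j$-cycle in $K_n$ of mass at most $C\ell^j$ that bounds no chain of mass less than $e^{c\ell}$.
\end{thm}

\begin{proof} Write $F_n=B_1*\cdots*B_j*\langle t\rangle*F'$, with each $B_i$ of rank two. Represent this by a graph consisting of a circuit with $j$ vertices, which carries $t$, a rose for $B_i$ at the $i$-th vertex, and a rose for $F'$ at the first vertex. Let $T_0$ be its universal cover.

The circuit has two half-edges at the $i$-th vertex, and each can be pushed around the rose $B_i$. Together with an automorphism $\tau_i$ of $B_i$ chosen as in case (1) of Theorem~\ref{lower}, these pushes generate a subgroup $M_i\leq Out(F_n)$ containing null words $w_{\ell,i}$ as before. The groups $M_i$ commute with one another.

Let $d_i\colon K_n\to\R^2$ be the map defined by $B_i$ and the markers $t$ and $t\inv$, extended affinely over simplices. In a tree $\Phi_1\cdots\Phi_jT_0$ with $\Phi_i\in M_i$, the axis of $t$ enters and leaves the minimal subtree of $B_i$ through the two pushed half-edges. So the value of $d_i$ depends only on $\Phi_i$, and it goes once around a parallelogram $\Pi_\ell$ as $\Phi_i$ runs along $w_{\ell,i}$.

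Since $K_n$ is contractible, the orbit map extends to an equivariant map from the product of the Cayley graphs of the $M_i$ to $K_n$. We may take it to be simplicial on an invariant subdivision. The product of the loops $w_{\ell,i}$ is a torus made of $(8\ell+4)^j$ cubes, and its image is a $j$-cycle $z_\ell$ of mass at most $C\ell^j$.

Suppose that $z_\ell$ bounds a chain of mass $A$. For each $i$, consider the $d_i$-images of the simplices of this chain, and the convex hulls of the $d_i$-images of the cubes of the torus. By Lemma~\ref{plane} their total area is at most $C(A+\ell^j)$. If this is less than the area of $\Pi_\ell$, choose a point $a_i$ in the interior of $\Pi_\ell$ that lies in none of them.

Then $(d_1,\ldots,d_j)$ maps the chain into $\prod_i(\R^2-\{a_i\})$, so the image of the torus is null-homologous there. But the straight-line homotopy, which stays in the convex hulls just considered, deforms that image to the product of the $j$ loops $\partial\Pi_\ell$. This product generates $H_j\big(\prod_i(\R^2-\{a_i\})\big)\cong\Z$, a contradiction. So $C(A+\ell^j)$ is at least the area of $\Pi_\ell$, which grows exponentially.
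\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} M. Bestvina and M. Feighn, {\em Bounding the complexity of simplicial group actions on trees}, Invent. Math. 103 (1991).

\bibitem{Bor} A. Borel, {\em Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{BV95} M. R. Bridson and K. Vogtmann, {\em On the geometry of the automorphism group of a free group}, Bull. London Math. Soc. 27 (1995).

\bibitem{BV06} M. R. Bridson and K. Vogtmann, {\em Automorphism groups of free groups, surface groups and free abelian groups}, Proc. Sympos. Pure Math. 74 (2006).

\bibitem{BV12} M. R. Bridson and K. Vogtmann, {\em The Dehn functions of $Out(F_n)$ and $Aut(F_n)$}, Ann. Inst. Fourier 62 (2012).

\bibitem{Bro} K. S. Brown, {\em Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra 32 (1984).

\bibitem{CCV} R. Charney, J. Crisp and K. Vogtmann, {\em Automorphisms of 2-dimensional right-angled Artin groups}, Geom. Topol. 11 (2007).

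\bibitem{CSV} R. Charney, N. Stambaugh and K. Vogtmann, {\em Outer space for untwisted automorphisms of right-angled Artin groups}, Geom. Topol. 21 (2017).

\bibitem{ChVo} R. Charney and K. Vogtmann, {\em Finiteness properties of automorphism groups of right-angled Artin groups}, Bull. London Math. Soc. 41 (2009).

\bibitem{DayPeak} M. B. Day, {\em Peak reduction and finite presentations for automorphism groups of right-angled Artin groups}, Geom. Topol. 13 (2009).

\bibitem{DaySymp} M. B. Day, {\em Symplectic structures on right-angled Artin groups: between the mapping class group and the symplectic group}, Geom. Topol. 13 (2009).

\bibitem{DW} M. B. Day and R. D. Wade, {\em Relative automorphism groups of right-angled Artin groups}, J. Topol. 12 (2019).

\bibitem{Eps} D. B. A. Epstein et al., {\em Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{FR} D. I. Fouxe-Rabinovitch, {\em \"Uber die Automorphismengruppen der freien Produkte II}, Mat. Sbornik 9 (1941).

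\bibitem{GK} K. Gongopadhyay and L. Kundu, preprint on the Dehn function of the palindromic subgroup of $Aut(F_n)$.

\bibitem{Gro} M. Gromov, {\em Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem{GL} V. Guirardel and G. Levitt, {\em The outer space of a free product}, Proc. London Math. Soc. 94 (2007).

\bibitem{GS} V. Guirardel and A. Sale, {\em Vastness properties of automorphism groups of RAAGs}, J. Topol. 11 (2018).

\bibitem{HM} M. Handel and L. Mosher, {\em Lipschitz retraction and distortion for subgroups of $Out(F_n)$}, Geom. Topol. 17 (2013).

\bibitem{HV} A. Hatcher and K. Vogtmann, {\em Isoperimetric inequalities for automorphism groups of free groups}, Pacific J. Math. 173 (1996).

\bibitem{JOR} R. Ji, C. Ogle and B. Ramsey, {\em $\mathcal B$-bounded cohomology and applications}, Internat. J. Algebra Comput. 23 (2013).

\bibitem{Lau} M. R. Laurence, {\em A generating set for the automorphism group of a graph group}, J. London Math. Soc. 52 (1995).

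\bibitem{Leu} E. Leuzinger, {\em On polyhedral retracts and compactifications of locally symmetric spaces}, Differential Geom. Appl. 20 (2004).

\bibitem{LY} E. Leuzinger and R. Young, {\em Filling functions of arithmetic groups}, Ann. of Math. 193 (2021).

\bibitem{MV} B. Millard and K. Vogtmann, {\em Cube complexes and abelian subgroups of automorphism groups of RAAGs}, Math. Proc. Cambridge Philos. Soc. 170 (2021).

\bibitem{Ser} H. Servatius, {\em Automorphisms of graph groups}, J. Algebra 126 (1989).

\bibitem{Sta} J. R. Stallings, {\em Topology of finite graphs}, Invent. Math. 71 (1983).

\bibitem{You} R. Young, {\em The Dehn function of $SL(n;\Z)$}, Ann. of Math. 177 (2013).

\end{thebibliography}

\end{document}
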